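\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rem}{Remark}
\newtheorem{alem}{Lemma}[section]

\title{Renewal theory on semisimple Lie groups.\\ Application to finitely supported random walks}
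\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} {\it Let $(S_n)_{n\geq0}$ be a random walk on a noncompact semisimple Lie group $G$, and let $D\subset G$ be a bounded set. Under a smoothing condition on the law of the increments, we give an equivalent of $\P(S_n\in gD)$ which is uniform for $g$ at distance up to order $n$, walls of the Weyl chamber included. We deduce an equivalent of the renewal measure of $gD$ in every direction, that is, the Ney--Spitzer theorem for $G$. Neither isotropy nor a density is required. When $G$ is simple, the results apply to suitable finitely supported walks on every finitely generated dense subgroup with algebraic entries.}

\section{Introduction}

Let $G$ be a connected noncompact semisimple Lie group with finite centre. Let $X_1,X_2,\ldots$ be independent $G$-valued random variables with law $\mu$, and let $\mu^n$ be the law of $S_n=X_1\cdots X_n$. The renewal problem on $G$ asks for an equivalent of
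\begin{equation}\label{U}
U_z(gD)=\sum_{n\geq0}z^n\,\P(S_n\in gD)\qquad(z>0)
\end{equation}
when $D$ is a fixed bounded set and $g$ goes to infinity. Non-degenerate walks on $G$ escape at linear speed, so this problem belongs to the non-centered case. We first fix the notation, then recall what is known.

\begin{itemize}
\item[-] $K$ is a maximal compact subgroup and $\fa$ a Cartan subspace, with the Killing form $\ps\cdot\cdot$. We set $d=\dim\fa$ and $B_R=\{s\in\fa:\|s\|<R\}$. The closed Weyl chamber is $\fa^+$, the Weyl group is $W$, its longest element is $w_0$, and $\iota=-w_0$.
\item[-] Roots are viewed as vectors of $\fa$. The positive, positive indivisible and simple roots form the sets $\Delta^+\supset\Delta^+_0\supset\Pi$. The multiplicities are $m_\alpha$, and
$$\rho=\tfrac12\sum_{\alpha\in\Delta^+}m_\alpha\alpha,\qquad m=|\Delta_0^+|,\qquad \nu=d+2m,\qquad \varpi(\zeta)=\prod_{\alpha\in\Delta_0^+}\ps\alpha\zeta .$$
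\item[-] $\kappa(g)\in\fa^+$ is defined by $g\in Ke^{\kappa(g)}K$, and $|g|=\|\kappa(g)\|$. We write $\ell(g)\geq|g|$ for the distance from $e$ to $g$ in the left-invariant metric given by the Killing form and the Cartan involution. The Haar measure is $\prod_{\alpha\in\Delta^+}(2\sinh\ps\alpha H)^{m_\alpha}\,dk\,dH\,dk'$ in the coordinates $ke^Hk'$. ``Isotropic'' means bi-$K$-invariant.
\item[-] $\cB=G/P$ is the full flag manifold, $b_0$ its base point, $db$ its $K$-invariant probability, and $(w,w')=\int ww'\,db$. The Iwasawa cocycle is defined by $gk\in Ke^{\sigma(g,kb_0)}N$.
\item[-] For $\zeta\in\fa+i\fa$, the principal series and the spherical function are
$$\pi_\zeta(g)w(b)=e^{-\ps{\rho+\zeta}{\sigma(g^{-1},b)}}\,w(g^{-1}b),\qquad \varphi_\zeta(g)=(\pi_\zeta(g)1,1),\qquad\Xi=\varphi_0 .$$
We write $\hat h(\zeta)=\int h\varphi_\zeta\,dg$, and $\bc$ is Harish-Chandra's function, with $\bc(\rho)=1$.
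\end{itemize}
The following facts are standard \cite{BQ,Hel}. The transpose of $\pi_\zeta(g)$ is $\pi_{-\zeta}(g^{-1})$, the function $\zeta\mapsto\varphi_\zeta$ is $W$-invariant, and
\begin{equation}\label{std}
\|\sigma(x,b)\|\leq|x|,\qquad\|\kappa(xgy)-\kappa(g)\|\leq|x|+|y|,\qquad \Xi(xgy)\leq e^{\|\rho\|(|x|+|y|)}\,\Xi(g).
\end{equation}
We shall also use Anker's estimate \cite{An}:
\begin{equation}\label{anker}
\Xi(e^H)\asymp[H]\,e^{-\ps\rho H}\quad(H\in\fa^+),\qquad\text{where }[H]=\prod_{\alpha\in\Delta_0^+}(1+\ps\alpha H).
\end{equation}

\noindent{\it Renewal theory in $\R^d$ and for Markov random walks.}\\[0.1cm]
Ney and Spitzer \cite{NS} found the equivalent of the Green function of a non-centered walk on $\Z^d$, in all directions, under exponential moment conditions. Stam \cite{St} treated the direction of the mean under polynomial moments. Babillot \cite{Ba} extended the theory to Markov random walks by Fourier operators. Guibourg and Herv\'e \cite{GH} reached almost optimal moment conditions in that setting, and they mention the geometry of groups as a field for further applications.

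The cocycle $\sigma$ defines a Markov random walk in $\fa$ driven by a chain on $\cB$. Theorems of this kind therefore describe $\kappa(S_n)$, that is, the mass of the shells $Ke^HDK$ (see \cite{BQ}). But it takes about $e^{2\ps\rho H}$ sets $gD$ to cover such a shell. Problem (\ref U) asks how the mass is shared among them.

\medskip\noindent{\it Known results on the group.}\\[0.1cm]
For spread-out laws, Bougerol \cite{Bo} proved that $\P(S_n\in D)$ behaves like a multiple of $n^{-\nu/2}\varrho^n$, where $\varrho$ is the spectral radius. Kogler \cite{Ko} proved a theorem of this type on $G/K$ for some finitely supported laws, building on Bourgain \cite{Bou} and on Boutonnet, Ioana and Salehi Golsefidy \cite{BIS}. In both works the target is fixed.

For moving targets, the reference result in higher rank is that of Anker and Ji \cite{AJ} on the heat kernel and the Green function of the Laplacian of $G/K$. It is the analytic input of the book \cite{GJT}. Trojan \cite{Tr} obtained the analogue for isotropic finite range walks on affine buildings, which is used in \cite{RT}. Non-isotropic walks were treated by Lalley \cite{La} on trees, and Babillot \cite{Ba2} studied Green functions on a class of solvable groups. We know of no earlier equivalent of $\P(S_n\in gD)$ or of (\ref U), with $g\to\infty$, for finitely supported laws generating a dense subgroup, even in $SL_2(\R)$. Nor do we know of a published equivalent, uniform up to the walls, for non-isotropic densities in higher rank.

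\medskip\noindent{\it The content of the paper.}\\[0.1cm]
In Section~\ref{s2} we introduce a condition on $\mu$, called Hypothesis $\cS(R)$. Under this condition, Theorem~\ref{T1} is a local limit theorem on $G$ in the range of large deviations, and Theorem~\ref{T2} solves problem (\ref U) in all directions. A single formula covers the interior of the chamber and all its faces: the whole anisotropy of the walk is carried by one matrix coefficient of $\pi_0$.

The proof has three parts. The averages of $\mu^n$ over $K\times K$ are computed by spherical Fourier analysis. A weighted Sobolev estimate then gives a sharp upper bound and equicontinuity for $\mu^n*f$, although $\mu$ may be purely atomic. Finally, a maximum principle removes the averages, one side at a time.

Two ideas are borrowed. Splitting $\mu$ into a smoothing part and a small remainder, in order to make the Fourier operators quasi-compact, comes from \cite{Bou,BIS,Ko}. Shifting the contour in Harish-Chandra's expansion and integrating by parts against $\varpi(\partial)$ follows the Gaussian computation of \cite{AJ}; see \cite{Tr} for non-Gaussian symbols on buildings.

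Section~\ref{s3} checks the hypothesis for absolutely continuous laws and for a class of finitely supported laws. The spherical computations are in Appendix~\ref{A}.

\section{Local and renewal theorems on $G$ (Fourier method)}\label{s2}

For a finite signed measure $\eta$, let $\|\eta\|_\op$ be the norm of $F\mapsto\eta*F$ on $L^2(G)$. Let $\check\mu$ be the image of $\mu$ under $g\mapsto g^{-1}$. We set
\begin{equation}\label{varrho}
\varrho=\limsup_n\Big(\int\Xi\,d\mu^n\Big)^{1/n}\ \geq\ \exp\Big(-\|\rho\|\int|x|\,d\mu(x)\Big),
\end{equation}
where the inequality follows from (\ref{std}) and Jensen's inequality. The constant $c_G$ below depends only on $G$ and is specified in Subsection~\ref{s21}.

\medskip\noindent{\bf Hypothesis $\cS(R)$.} {\it Let $R>0$ and $a=R+c_G$. We require that $\int e^{a\ell}\,d\mu<\infty$ and that:
\begin{enumerate}[(i)]
\item the semigroup $\bigcup_{n\geq1}\supp\mu^n$ is dense in $G$ and contains $e$;
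\item there are an integer $r\geq1$, a number $\theta\in(0,\varrho)$ and $\phi\in C_c^\infty(G,\R)$ such that $\eta=\mu^r-\phi\,dx$ satisfies
$$\|\eta\|_\op+\int\big(e^{a\ell(x)}-1\big)\,d|\eta|(x)\leq\theta^r .$$
\end{enumerate}}

Condition (ii) says that the walk damps high frequencies faster than its steps distort them. The hypothesis holds for $\check\mu$ whenever it holds for $\mu$, and objects attached to $\check\mu$ carry a check. The Fourier operators are $T_\zeta=\int\pi_\zeta(x)\,d\mu(x)$, acting on $L^2(\cB)$.

\begin{pro}\label{P1}
Assume $\cS(R)$.
\begin{enumerate}[(a)]
\item For $s\in B_R$, the operator $T_s$ has a simple dominant eigenvalue $\lambda(s)\geq\lambda(0)=\varrho$. It has a positive continuous eigenfunction $u_s$ with $\int u_s\,db=1$, and $s\mapsto u_s\in C(\cB)$ is analytic.
\item The functions $\Lambda=\log\lambda$ and $L(s)=1/(u_s,\check u_{-s})$ are analytic and $W$-invariant. The matrix $\Sigma_s=\mathrm{Hess}\,\Lambda(s)$ is positive-definite.
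\item Let $R'<R$ and let $\delta>0$ be small. There is $c>0$ such that, uniformly in $\zeta=s+i\xi$ with $\|s\|\leq R'$,
$$\int\varphi_\zeta\,d\mu^n=\begin{cases}\lambda(\zeta)^nL(\zeta)+O(\lambda(s)^ne^{-cn})&\text{if }\|\xi\|\leq2\delta,\\ O(\lambda(s)^ne^{-cn})&\text{if }\|\xi\|\geq\delta.\end{cases}$$
\end{enumerate}
\end{pro}

By (b), $\nabla\Lambda$ is a diffeomorphism from $B_R$ onto a neighbourhood of $0$. Also, for each root $\alpha$, the ratio $\ps\alpha{\nabla\Lambda(s)}/\ps\alpha s$ extends to a positive analytic function. Hence $s\in\fa^+$ if and only if $\nabla\Lambda(s)\in\fa^+$, and $Q(s)=\varpi(\nabla\Lambda(s))/\varpi(s)$ is positive. The function $\bb=\varpi\bc$ is positive and continuous on $\fa^+$. Let $\partial_\alpha$ be the derivative along $\alpha$, let $\varpi(\partial)=\prod_{\alpha\in\Delta_0^+}\partial_\alpha$, and let $\gamma$ be the positive constant $|W|/(\varpi(\partial)\varpi)$. For $s\in\fa^+\cap B_R$ we define
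$$\sC(s)=\frac{L(s)}{(2\pi)^{d/2}\,\gamma\,\bb(0)\,\bb(s)\,Q(s)\,(\det\Sigma_s)^{1/2}},\qquad\Psi_s(g)=\big(\pi_0(g)\check u_{\iota s}\,,\,u_s\big).$$
Note that $\Psi_s\asymp\Xi$. When $\kappa(g)/n\in\nabla\Lambda(B_R)$, we define $s=s_n(g)\in\fa^+$ by $\nabla\Lambda(s)=\kappa(g)/n$, and we set
$$M_n(g)=\sC(s)\,n^{-\nu/2}\,\lambda(s)^n\,e^{-\ps s{\kappa(g)}}\,\Psi_s(g).$$
From now on, $D$ is a relatively compact Borel set with positive Haar measure and negligible boundary.

\begin{theo}\label{T1}
Assume $\cS(R)$ and let $R'<R$. Then
$$\P(S_n\in gD)\ \sim\ \int_{gD}M_n(x)\,dx\qquad(n\to\infty),$$
uniformly over all $g$ such that $\kappa(g)/n\in\nabla\Lambda(\overline B_{R'})$. In the same range, $\mu^n*f(g)\sim M_n*f(g)$ for every nonzero $f\geq0$ in $C_c(G)$.
\end{theo}

\begin{theo}\label{T2}
Assume $\cS(R)$, and write $H=\kappa(g)$. In each of the two cases below,
$$U_z(gD)\ \sim\ \int_{gD}\cG_z(x)\,dx\qquad(g\to\infty).$$
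\begin{enumerate}[(a)]
\item Suppose that $0<z<1/\varrho$ and that $\cC_z=\{s\in B_R:z\lambda(s)\leq1\}$ is compact. For $H\neq0$, let $(s,t)$ be the unique pair with $z\lambda(s)=1$, $t>0$ and $H=t\nabla\Lambda(s)$. Then
$$\cG_z(g)=\frac{\sqrt{2\pi}\ \sC(s)}{\|\Sigma_s^{-1/2}\nabla\Lambda(s)\|}\ t^{-\frac{\nu-1}2}\,e^{-\ps sH}\,\Psi_s(g).$$
\item Suppose that $z=1/\varrho$. Then
$$\cG_z(g)=\sC(0)\,\Gamma\big(\tfrac\nu2-1\big)\,\Big(\tfrac12\ps H{\Sigma_0^{-1}H}\Big)^{1-\frac\nu2}\,\Psi_0(g).$$
\end{enumerate}
\end{theo}

\begin{rem}\rm
For fixed $g$, Theorem~\ref{T1} takes Bougerol's form $\P(S_n\in D)\sim\sC(0)\,n^{-\nu/2}\varrho^n\int_D\Psi_0$. For isotropic $\mu$ one has $\Psi_s=\Xi$. By (\ref{anker}), the order of magnitude in Theorem~\ref{T2}(a) is $[H]\,\|H\|^{-(\nu-1)/2}e^{-\ps{s+\rho}H}$, which has the shape found in \cite{AJ} for the Laplacian.
\end{rem}

\begin{rem}\label{R2}\rm
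Take $z=1$ and $R>\|\rho\|$. Since $\varphi_\rho=1$, we have $\lambda(\rho)=L(\rho)=1$. The vector $\vec m=\nabla\Lambda(\rho)$ is the Lyapunov vector, and $u_\rho\,db$ and $\check u_\rho\,db$ are the stationary measures of $\mu$ and $\check\mu$. Lemmas~\ref{A1} and~\ref{A2} give, for $g=ke^{t\vec m}k'$ and $t\to\infty$,
$$\cG_1(g)\sim(2\pi t)^{-\frac{d-1}2}\,\frac{(\det\Sigma_\rho)^{-1/2}}{\|\Sigma_\rho^{-1/2}\vec m\|}\ e^{-2t\ps\rho{\vec m}}\ u_\rho(kb_0)\,\check u_\rho(k'^{-1}w_0b_0).$$
The first two factors are those of the renewal theorem in $\R^d$ \cite{GH}. The third is the inverse of the volume density of the shell. The last two say how the mass is shared inside the shell.
\end{rem}

We assume $\cS(R)$ for the rest of this section. The letters $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Action of the remainder $\eta$ on smooth functions}\label{s21}

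An element $X\in\fg$ acts by $XF(g)=\frac d{dt}F(e^{tX}g)|_{t=0}$. Let $\cD$ be the space of right-invariant differential operators of order at most $\dim G+1$, with a fixed Euclidean norm. The jet $JF(x)\in\cD^*$ is the linear form $\mathsf D\mapsto\mathsf DF(x)$. We have $J(\delta_y*F)(x)=\tau(y)JF(y^{-1}x)$, where $\tau$ is the contragredient of the adjoint representation on $\cD$. With $c_1=\sup_{\|X\|=1}\|d\tau(X)\|$, we have $\|\tau(y)-1\|\leq e^{c_1\ell(y)}-1$. We set
$$c_G=c_1+2\|\rho\|+1 .$$

\begin{lem}\label{L1}
For every smooth $F$, every $g\in G$, every $k\geq0$ and every unit vector $X\in\fg$,
$$|\eta^k*F(g)|+|X(\eta^k*F)(g)|\leq C\,\theta^{rk}\,\sup_{x\in G}e^{-(R+\|\rho\|)|x|}\,\|JF(xg)\| ,$$
provided that the supremum is finite.
\end{lem}

\begin{proof}
Right translations commute with $J$ and with left convolutions, so we may take $g=e$. The moment of $\eta$ allows differentiation under the integral sign. Put $a_1=R+2\|\rho\|+1$ and $\widetilde F=e^{-a_1|\cdot|}JF$. Then
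$$\widetilde{\eta*F}(x)=\int e^{a_1(|y^{-1}x|-|x|)}\,\tau(y)\,\widetilde F(y^{-1}x)\,d\eta(y).$$
The matrix $e^{a_1(|y^{-1}x|-|x|)}\tau(y)$ is within $e^{a\ell(y)}-1$ of the identity. Condition (ii) and Minkowski's inequality therefore give $\|\widetilde{\eta*F}\|_2\leq\theta^r\|\widetilde F\|_2$, and this can be iterated. Since $\int e^{-2(\|\rho\|+1)|x|}dx<\infty$, the norm $\|\widetilde F\|_2$ is at most $C$ times the supremum in the statement. Sobolev's inequality in a neighbourhood of $e$ ends the proof.
\end{proof}

\subsection{Study of the Fourier operators}

\begin{proof}[Proof of Proposition~\ref{P1}]
Let $\zeta=s+i\xi$ with $\|s\|<R$. The map $\zeta\mapsto T_\zeta$ is holomorphic, and $T_\zeta^r=\pi_\zeta(\phi)+\pi_\zeta(\eta)$.

\smallskip\noindent$\bullet$ {\it Quasi-compactness.} The representation $\pi_{i\xi}$ is induced from a unitary character of the amenable group $P$. It is thus weakly contained in the regular representation, and $\|\pi_{i\xi}(\eta)\|\leq\|\eta\|_\op$. Since $\|\pi_\zeta(x)-\pi_{i\xi}(x)\|\leq e^{R|x|}-1$, we get $\|\pi_\zeta(\eta)\|\leq\theta^r$. In Iwasawa coordinates, $\pi_\zeta(\phi)$ has a kernel of the form $\int_\fa t(b,b',H)e^{\ps\zeta H}dH$ with $t\in C_c^\infty(\cB\times\cB\times\fa)$. Consequently the essential spectral radius of $T_\zeta$ is at most $\theta$, and
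\begin{equation}\label{high}
\|T_\zeta^r\|\leq\theta^r+o(1)\quad\text{as }\|\xi\|\to\infty,\text{ uniformly in }s.
\end{equation}

\noindent$\bullet$ {\it Continuity of eigenfunctions.} For $w\in L^2(\cB)$, apply Lemma~\ref{L1} at points of $K$ to the function $F(g)=\pi_\zeta(g^{-1})\pi_\zeta(\phi)w\,(b_0)$. For $\mathsf D\in\cD$, the function $\mathsf DF$ is given by the same formula with $\mathsf D\phi$ in place of $\phi$. Hence $\|JF(g)\|\leq Ce^{(R+\|\rho\|)|g|}\|w\|_2$, and we obtain
$$\|\pi_\zeta(\eta)^k\pi_\zeta(\phi)w\|_\infty\leq C\theta^{rk}\|w\|_2 .$$
If $T_\zeta w=\beta w$ with $|\beta|>\theta$, then
\begin{equation}\label{series}
w=\sum_{k\geq0}\beta^{-r(k+1)}\,\pi_\zeta(\eta)^k\,\pi_\zeta(\phi)w .
\end{equation}
The series converges uniformly, so $w$ is continuous.

\smallskip\noindent$\bullet$ {\it The leading eigenvalue.} The function $s\mapsto\varphi_s(x)$ is convex and $W$-invariant, so $\varphi_s\geq\Xi$. The spectral radius $\lambda(s)$ of $T_s$ is therefore at least $\varrho>\theta$. A positive operator whose spectral radius exceeds its essential spectral radius has a nonnegative eigenvector for that value \cite{Nu}. Call it $u_s$. If $u_s(b)=0$, then $u_s(x^{-1}b)=0$ for all $x\in\bigcup_n\supp\mu^n$, and (i) gives $u_s=0$. Thus $u_s>0$. Applied to a difference, the same argument shows that nonnegative eigenfunctions for $\lambda(s)$ are proportional. The transpose of $T_s$ is $\check T_{-s}$, and it has the positive eigenfunction $\check u_{-s}$.

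Since $|T_\zeta w|\leq T_s|w|$, the spectral radius of $T_\zeta$ is at most $\lambda(s)$. Suppose that $T_\zeta w=\beta w$ with $w\neq0$ and $|\beta|=\lambda(s)$. Pairing $\lambda(s)|w|\leq T_s|w|$ with $\check u_{-s}$ shows that this inequality is an equality. So we may assume $|w|=u_s$. The continuous function $v=w/u_s$ then satisfies
$$e^{-i\ps\xi{\sigma(x^{-1},b)}}\,v(x^{-1}b)=\frac{\beta}{\lambda(s)}\,v(b)\qquad(x\in\supp\mu,\ b\in\cB).$$
The left side defines a continuous representation of $G$ on $C(\cB)$. By (i), the line spanned by $v$ is invariant under $G$. Since $G$ has no nontrivial character, $G$ fixes $v$. It follows that $\beta=\lambda(s)$, that $v$ is constant, and that $\xi=0$.

Hence $T_\zeta$ has spectral radius less than $\lambda(s)$ when $\xi\neq0$. The only peripheral eigenvalue of $T_s$ is $\lambda(s)$, and it is algebraically simple because $(u_s,\check u_{-s})\neq0$. We have $\int\varphi_\zeta\,d\mu^n=(T_\zeta^n1,1)$, so analytic perturbation theory, compactness and (\ref{high}) give (c). In particular $\lambda(0)=\varrho$, and $\lambda$ and $L$ inherit the $W$-invariance of $\varphi_\zeta$. By (\ref{series}), the eigenfunction is analytic with values in $C(\cB)$.

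\smallskip\noindent$\bullet$ {\it The Hessian.} Fix $\xi\neq0$ and set
$$\psi_t(x,b)=-\ps{\rho+s+t\xi}{\sigma(x^{-1},b)}+\log u_{s+t\xi}(x^{-1}b)-\log u_{s+t\xi}(b)-\Lambda(s+t\xi).$$
Then $\int e^{\psi_t(x,b)}d\mu(x)=1$ for all $b$. Under the probability $L(s)e^{\psi_0(x,b)}u_s(b)\check u_{-s}(b)\,d\mu(x)\,db$, the points $b$ and $x^{-1}b$ have the same law. Differentiating twice at $t=0$ and integrating, we find $\ps\xi{\Sigma_s\xi}=\mathbb E[(\psi_0')^2]$. If this vanished, then $u_s\exp(i\,\partial_t\log u_{s+t\xi}|_{t=0})$ would be an eigenfunction of $T_{s+i\xi}$ for an eigenvalue of modulus $\lambda(s)$. This has just been excluded.
\end{proof}

\subsection{Isotropic averages and the a priori bound}

For $s\in\fa^+\cap B_R$ we use the envelope
$$E_n^s(g)=(1+n)^{-\nu/2}\,\lambda(s)^n\,e^{-\ps s{\kappa(g)}}\,\Xi(g).$$
By (\ref{std}) it satisfies
\begin{equation}\label{env}
E_n^s(xg)\leq e^{(R+\|\rho\|)|x|}\,E_n^s(g).
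\end{equation}
A sequence $(n_j,g_j)$ is \emph{directed towards} $s\in\fa^+\cap B_R$ if $n_j\to\infty$ and $s_j:=s_{n_j}(g_j)\to s$. We then write $E_j=E_{n_j}^{s_j}(g_j)$. A directed sequence remains directed towards $s$ when $n_j$ is shifted by a constant and $g_j$ is multiplied by bounded elements. The next two propositions are proved in Appendix~\ref{A}.

\begin{pro}\label{P2}
Let $h,h'\in C_c^\infty(G)$ be isotropic and nonnegative, and let $R'<R$.
\begin{enumerate}[(a)]
\item We have $h'*\mu^n*h\leq C\,E_n^s$ on $G$, for all $n\geq0$ and all $s\in\fa^+\cap\overline B_{R'}$.
\item If $(n_j,g_j)$ is directed towards $s$, then $h'*\mu^{n_j}*h(g_j)/E_j\to\sC(s)\,\hat h(s)\,\hat h'(s)$.
\end{enumerate}
\end{pro}

\begin{pro}\label{P3}
Let $(n_j,g_j)$ be directed towards $s$, and let $k\in\Z$. Locally uniformly in $x,y\in G$,
$$\frac{M_{n_j-k}(x^{-1}g_jy^{-1})}{E_j}=\sC(s)\,\lambda(s)^{-k}\ \frac{\big(\pi_0(g_j)\,\pi_{\iota s}(y^{-1})\check u_{\iota s}\,,\,\pi_s(x)u_s\big)}{\Xi(g_j)}+o(1).$$
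\end{pro}

The following lemma plays the role of a Harnack inequality for $\mu$.

\begin{lem}\label{L2}
Let $f\in C_c^\infty(G)$ and $R'<R$. For all $n\geq0$, all $s\in\fa^+\cap\overline B_{R'}$ and all unit vectors $X\in\fg$,
$$|\mu^n*f|+|X(\mu^n*f)|\leq C\,E_n^s\quad\text{on }G .$$
\end{lem}

\begin{proof}
Write $n=rq+l$ with $0\leq l<r$. Then
$$\mu^n*f=\eta^q*(\mu^l*f)+\sum_{k=0}^{q-1}\eta^k*\big(\phi*\mu^{n-r(k+1)}*f\big).$$
Choose an isotropic $h\in C_c^\infty(G)$ which dominates $|f|$ and $|\mathsf D\phi|$ for all unit $\mathsf D\in\cD$. Since $\mathsf D(\phi*\mu^i*f)=(\mathsf D\phi)*\mu^i*f$, Proposition~\ref{P2}(a) gives $\|J(\phi*\mu^i*f)\|\leq CE_i^s$. For the first term, the moment of $\mu$ gives
$$\|J(\mu^l*f)(g)\|\leq C\int_{g(\supp f)^{-1}}e^{c_1\ell(y)}\,d\mu^l(y)\leq Ce^{-(R+\|\rho\|)|g|}\leq CE_0^s(g).$$
By Lemma~\ref{L1} and (\ref{env}), the quantity to be estimated is at most
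$$C\theta^{rq}E_0^s+C\sum_{k<q}\theta^{rk}E^s_{n-r(k+1)} .$$
This is at most $CE_n^s$, because $\theta<\varrho\leq\lambda(s)$ and $(1+n)/(1+n-i)\leq1+i$.
\end{proof}

\subsection{Removing the averages: proof of Theorem~\ref{T1}}

For sequences of positive functions, we write $A_n\approx A_n'$ if $A_{n_j}(g_j)/A'_{n_j}(g_j)\to1$ along every directed sequence. By compactness, this is the uniform equivalence of Theorem~\ref{T1} for all $R'<R$. We fix a nonzero isotropic function $h\geq0$ in $C_c^\infty(G)$.

\begin{lem}\label{L3}
Let $f\in C_c^\infty(G)$ be nonnegative and nonzero. If $h*\mu^n*f\approx h*M_n*f$, then $\mu^n*f\approx M_n*f$.
\end{lem}

\begin{proof}
Fix $s$, and let $(n_j,g_j)$ be directed towards $s$. By Proposition~\ref{P3}, locally uniformly in $x$,
\begin{equation}\label{Mf}
\lambda(s)^k\,M_{n_j-k}*f(x^{-1}g_j)/E_j=\int\pi_s(x)u_s\,d\beta_j+o(1).
\end{equation}
Here $\beta_j=\sC(s)\,\Xi(g_j)^{-1}\pi_0(g_j)w\,db$, where $w=\int f(y)\pi_{\iota s}(y^{-1})\check u_{\iota s}\,dy$ is positive and continuous. The masses of the $\beta_j$ lie between two positive constants which depend only on $s$ and $f$.

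Let $\bar c$ be the supremum of $\limsup_j\mu^{n_j}*f(g_j)/M_{n_j}*f(g_j)$ over all sequences directed towards $s$. It is finite by (\ref{Mf}) and Lemma~\ref{L2}. A diagonal argument provides a sequence along which the ratio tends to $\bar c$, and we work with this sequence.

By Lemma~\ref{L2} and (\ref{env}), we may extract a subsequence such that $\beta_j\to\beta$ weakly and, for every $k\geq0$,
$$\lambda(s)^k\,\mu^{n_j-k}*f(x^{-1}g_j)/E_j\longrightarrow F_k(x)\quad\text{locally uniformly in }x.$$
On each compact set, the $F_k$ are Lipschitz with a constant independent of $k$. Put $F_*(x)=\int\pi_s(x)u_s\,d\beta$. This function is positive and continuous. The definition of $\bar c$ and (\ref{Mf}) give
$$F_k\leq\bar c\,F_*\quad\text{on }G,\qquad F_0(e)=\bar c\,F_*(e).$$
Next we have
$$\int F_k\,d\mu^k=\lambda(s)^kF_0(e),\qquad\int F_*\,d\mu^k=\lambda(s)^kF_*(e).$$
The first identity follows from $\mu^n=\mu^k*\mu^{n-k}$ by dominated convergence, using Lemma~\ref{L2} and (\ref{env}). The second follows from $T_su_s=\lambda(s)u_s$. The continuous function $\bar cF_*-F_k\geq0$ thus has zero integral against $\mu^k$, and it vanishes on $\supp\mu^k$.

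By (i), $e\in\supp\mu^{r_0}$ for some $r_0\geq1$, so the sets $\supp\mu^{r_0k}$ increase with $k$. The closure of their union is a closed semigroup containing $x^{r_0}$ for a dense set of $x$. It therefore contains $\exp\fg$, and it is equal to $G$. By equicontinuity, $F_{r_0k}\to\bar cF_*$ locally uniformly as $k\to\infty$.

On the other hand, the assumption of the lemma, applied to $(n_j-k,g_j)$, gives $\int hF_k\,dx=\int hF_*\,dx$ for every $k$. Hence $\bar c=1$. The same argument with reversed inequalities shows that the infimum of the lower limits is also $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Since $h$ is isotropic and $\hat h(-\iota s)=\hat h(s)$, we have
$$\int h(x)\pi_s(x)u_s\,dx=\hat h(s),\qquad\int h(y)\pi_{\iota s}(y^{-1})\check u_{\iota s}\,dy=\hat h(s).$$
Propositions~\ref{P2}(b) and~\ref{P3} then give $h*\mu^n*h\approx h*M_n*h$. By Lemma~\ref{L3}, $\mu^n*h\approx M_n*h$.

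We apply this conclusion to $\check\mu$ and to $g\mapsto h(g^{-1})$. We have $\kappa(g^{-1})=\iota\kappa(g)$, $\check\lambda=\lambda\circ\iota$, $\check L=L\circ\iota$ and $\bb\circ\iota=\bb$. It follows that $\check M_n(g^{-1})=M_n(g)$, and so $h*\mu^n\approx h*M_n$.

Let $f\in C_c^\infty(G)$ be nonnegative and nonzero. Convolution on the right by $f$ gives $h*\mu^n*f\approx h*M_n*f$. A second use of Lemma~\ref{L3} gives $\mu^n*f\approx M_n*f$.

Finally, let $f$ be continuous as in the theorem, or let $f=1_{D^{-1}}$. Then $f$ lies between two smooth functions $f_-$ and $f_+$ of the previous kind, supported in a fixed compact set, with $\int(f_+-f_-)$ arbitrarily small. Since $M_{n_j}(g_jy^{-1})\asymp E_j$ for bounded $y$, the equivalence extends to $f$. It remains to note that $\mu^n*1_{D^{-1}}(g)=\P(S_n\in gD)$.
\end{proof}

\subsection{Summation in time: proof of Theorem~\ref{T2}}\label{s25}

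For $\tau>0$ and $H=\tau\nabla\Lambda(s)$, set $\mathcal J(\tau,H)=\ps sH-\tau\Lambda(s)$. This is a smooth function of $(\tau,H)$, and
\begin{equation}\label{J}
\partial_\tau\mathcal J=-\Lambda(s),\qquad\nabla_H\mathcal J=s,\qquad\partial_\tau^2\mathcal J=\tau^{-1}\|\Sigma_s^{-1/2}\nabla\Lambda(s)\|^2 .
\end{equation}
By Lemma~\ref{L2}, locally uniformly in $s'\in\fa^+\cap B_R$,
\begin{equation}\label{cher}
\P(S_n\in gD)\leq C\,\lambda(s')^n\,e^{-\ps{s'}H}\,\Xi(g).
\end{equation}

\noindent{\it Case (a).} The set $\cC_z$ is a smooth, strictly convex body with $0$ in its interior. So $(s,t)$ is well defined, $s\in\fa^+$, $t\asymp\|H\|$, and $\ps s{\nabla\Lambda(s)}\geq c$. Fix a small $\delta>0$.

For $|n-t|>\delta t$, we use (\ref{cher}) with $s'=(1+\varepsilon)s$. This gives
$$z^n\,\P(S_n\in gD)\leq Ce^{-\ps sH}\,\Xi(g)\exp\big(\varepsilon\ps s{\nabla\Lambda(s)}(n-t)+C\varepsilon^2n\big).$$
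Take $|\varepsilon|$ small and $\varepsilon$ of the sign of $t-n$. The last factor is then at most $e^{-c(n+t)}$, so these terms are negligible.

For $|n-t|\leq\delta t$, Theorem~\ref{T1} applies. By (\ref J), the function $\tau\mapsto\mathcal J(\tau,H)-\tau\log z$ has its minimum $\ps sH$ at $\tau=t$, and its second derivative is of order $1/t$ in this window. By Proposition~\ref{P1}(a), $\sC(s')\Psi_{s'}(g)/(\sC(s)\Psi_s(g))\to1$ as $s'\to s$, uniformly in $g$. Laplace's method thus gives
$$\sum_{|n-t|\leq\delta t}z^nM_n(g)\sim\sC(s)\,t^{-\nu/2}\,e^{-\ps sH}\,\Psi_s(g)\ \frac{\sqrt{2\pi t}}{\|\Sigma_s^{-1/2}\nabla\Lambda(s)\|}=\cG_z(g).$$
Replacing $g$ by a point of $gD$ changes $t$ by $O(1)$. The same equivalence therefore holds uniformly on $gD$, and we integrate it.

\smallskip\noindent{\it Case (b).} Recall that $\nabla\Lambda(0)=0$. For $n<\|H\|/\delta$, we use (\ref{cher}) with $s'=\varepsilon H/\|H\|$ and $\varepsilon$ small compared with $\delta$. These terms contribute $O(e^{-c\|H\|}\Xi(g))$. For $n\geq\|H\|/\delta$, Theorem~\ref{T1} applies, $s_n(g)=O(\|H\|/n)$, and
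$$\varrho^{-n}e^{-\mathcal J(n,H)}=\exp\Big(-\frac{\ps H{\Sigma_0^{-1}H}}{2n}\big(1+O(\|H\|/n)\big)\Big).$$
Since $\nu\geq3$, dominated convergence on the scale $n\asymp\|H\|^2$ shows that the sum of the $\varrho^{-n}M_n(g)$ over this range is equivalent to
$$\sC(0)\,\Psi_0(g)\int_0^\infty\tau^{-\nu/2}\,e^{-\ps H{\Sigma_0^{-1}H}/(2\tau)}\,d\tau=\cG_z(g).$$
We integrate over $gD$ as before. \qed

\section{Applications to absolutely continuous and finitely supported laws}\label{s3}

Our first application concerns laws with a density.

\begin{cor}
Assume Condition (i).
\begin{enumerate}[(a)]
\item If some power of $\mu$ is absolutely continuous and $\int e^{(R+c_G)\ell}d\mu<\infty$, then $\cS(R)$ holds.
\item If $\mu$ has a continuous compactly supported density $p$, then the densities $p_n$ of $\mu^n$ satisfy $p_n(g)\sim M_n(g)$, uniformly for $s_n(g)$ in any bounded set. Moreover $\sum_{n\geq1}z^np_n(g)\sim\cG_z(g)$ as $g\to\infty$, for every $z\in(0,1/\varrho]$.
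\end{enumerate}
\end{cor}

\begin{proof}
For (a), approximate the density of $\mu^r$ in $L^1(e^{a\ell}dx)$ by a function $\phi\in C_c^\infty(G)$. In (b), $\cS(R)$ holds for all $R$. Theorem~\ref{T1} and Proposition~\ref{P3} give $p_n=\mu^{n-1}*p\approx M_{n-1}*p\approx M_n$, because $\check T_{\iota s}\check u_{\iota s}=\lambda(s)\check u_{\iota s}$. The bound (\ref{cher}) holds for $p_n(g)$. Finally, $\Lambda$ is strictly convex on $\fa$ with a critical point, so $\cC_z$ is compact for large $R$. Subsection~\ref{s25} then applies to $\sum z^np_n$.
\end{proof}

Our main application concerns finitely supported laws. Let $G$ be simple, and let $\Gamma$ be a dense subgroup such that $\mathrm{Ad}(\Gamma)$ has algebraic entries in some basis of $\fg$. An example is $SL_n(\Z[1/2])$ in $SL_n(\R)$. We use the following restricted spectral gap theorem.

\medskip\noindent{\bf Theorem} (Boutonnet, Ioana and Salehi Golsefidy \cite[Theorem B]{BIS}). {\it Let $O\subset G$ be a nonempty relatively compact open set, and let $\mathcal V$ be a neighbourhood of $e$. There are a finite set $A\subset\Gamma\cap\mathcal V$ and a finite-dimensional subspace $V\subset L^2(O)$ such that $\mu_0=\frac1{2|A|}\sum_{x\in A}(\delta_x+\delta_{x^{-1}})$ satisfies $\|\mu_0*F\|_2\leq\frac12\|F\|_2$ for all $F\in L^2(O)$ orthogonal to $V$.}

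\begin{cor}\label{C2}
Let $G$ and $\Gamma$ be as above, and let $R>0$. There is a finitely supported symmetric law $\mu_0$ on $\Gamma$ with the following property. For every law $\mu'$ on $G$ which satisfies (i) and $\int e^{(R+c_G)\ell}d\mu'<\infty$, the law $\mu=(1-t)\mu_0+t\mu'$ satisfies $\cS(R)$ for all small $t>0$.

In particular, if $\Gamma$ is finitely generated, then it carries symmetric, finitely supported, generating laws for which Theorem~\ref{T1} holds and Theorem~\ref{T2} holds for every $z\in[1,1/\varrho]$.
\end{cor}

\begin{proof}
Fix $O$ and a real function $\chi\in C_c(O)$ with $\|\chi\|_2=1$. Put $\omega(y)=\int\chi(y^{-1}x)\chi(x)\,dx$. Choose a symmetric neighbourhood $\mathcal V$ of $e$ so small that, on $\mathcal V^2$,
$$|1-\omega|\leq0.025,\qquad e^{a\ell}-1\leq0.05,\qquad e^{-\|\rho\|\ell}\geq0.9 .$$
Let $\mu_0$ and $V$ be given by the theorem above.

Let $\psi$ be a smooth symmetric probability density, and let $\phi_0=\psi*\psi$. Convolution by $\phi_0$ is a self-adjoint operator lying between $0$ and $1$. If the support of $\psi$ is small enough, then $\supp\phi_0\subset\mathcal V$, $\supp\phi_0\cdot\supp\chi\subset O$, and $\|v-\phi_0*v\|_2\leq0.05\|v\|_2$ for all $v\in V$. Set $\eta_0=\mu_0-\mu_0*\phi_0$. This measure is carried by $\mathcal V^2$, and its total variation is at most $2$.

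Let $F\in L^2(\supp\chi)$. The function $F-\phi_0*F$ belongs to $L^2(O)$. Its norm is at most $\|F\|_2$, and its projection on $V$ has norm at most $0.05\|F\|_2$. Hence $\|\eta_0*F\|_2\leq0.55\|F\|_2$. The same bound holds for all right translates of such functions.

Now let $F,F'\in L^2(G)$ be arbitrary, and put $F_g(x)=\chi(xg)F(x)$. Then $\int\|F_g\|_2^2\,dg=\|F\|_2^2$, and
$$\int\ps{\eta_0*F_g}{F'_g}_{L^2}\,dg=\int\omega(y)\,\ps{\delta_y*F}{F'}_{L^2}\,d\eta_0(y).$$
By the Cauchy--Schwarz inequality, the left side is at most $0.55\|F\|_2\|F'\|_2$ in modulus. Therefore $\|\eta_0\|_\op\leq0.55+2\times0.025=0.6$.

We take $r=1$, $\phi=(1-t)\mu_0*\phi_0$ and $\eta=(1-t)\eta_0+t\mu'$. The left side of (ii) is at most $0.7+t\int e^{a\ell}d\mu'$. By (\ref{varrho}), $\varrho\geq0.9\exp(-t\|\rho\|\int\ell\,d\mu')$. So (ii) holds for small $t$, and (i) is inherited from $\mu'$.

For the last assertion, let $\mu'$ be uniform on a finite symmetric generating set of $\Gamma$. It remains to check that $\cC_z$ is compact for $z\geq1$, when $R$ is large in terms of $G$ alone. Since $W$ acts irreducibly on $\fa$, the convex hull of $Ws$ contains the ball of radius $c_0\|s\|$ for some $c_0=c_0(G)>0$. If $c_0\|s\|>\|\rho\|$, this hull contains $\tau\rho$ for some $\tau>1$. Convexity and $W$-invariance then give $\Lambda(s)\geq\Lambda(\tau\rho)>\Lambda(\rho)=0$. Hence $\cC_z\subset\overline B_{\|\rho\|/c_0}$, and any $R>\|\rho\|/c_0$ is suitable.
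\end{proof}

\noindent{\it Additional remarks.}\\
\indent The results do not cover all finitely supported laws, and the statements cannot hold as they stand for all of them. By Remark~\ref{R2}, they involve a continuous density of the stationary measure on $\cB$. Every countable Zariski dense subgroup of $SL_n(\R)$ carries finitely supported symmetric laws whose stationary measure is singular \cite{KL}. Walks on discrete subgroups are excluded by (i). We have not tried to optimize the constant $c_G$.

\appendix
\section{Proof of Propositions~\ref{P2} and~\ref{P3}}\label{A}

\subsection{Spherical functions near a face of the chamber}

We use the following facts from \cite[Ch.~IV, \S\S5--7]{Hel}.

\smallskip\noindent$\bullet$ For isotropic $F\in C_c^\infty(G)$, the transform $\hat F$ is entire, $W$-invariant and rapidly decreasing on vertical tubes, and
\begin{equation}\label{inv}
F(g)=\frac1{(2\pi)^d|W|}\int_\fa\hat F(i\xi)\,\varphi_{-i\xi}(g)\,\frac{d\xi}{\bc(i\xi)\bc(-i\xi)} .
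\end{equation}
The denominator is $W$-invariant.

\smallskip\noindent$\bullet$ (Gindikin--Karpelevich) We have $\bb(\zeta)=\prod_{\alpha\in\Delta_0^+}\bb_\alpha(\ps\alpha\zeta)$, where $\bb_\alpha$ depends only on the $W$-orbit of $\alpha$. Each $\bb_\alpha$ is holomorphic and zero-free on a half-plane $\mathrm{Re}>-\varepsilon$, and positive on $[0,\infty)$. Its inverse has polynomial growth on $\mathrm{Re}\geq0$.

\smallskip\noindent$\bullet$ (Harish-Chandra) For $H$ in the open chamber and generic $\zeta$,
\begin{equation}\label{HC}
\varphi_{-\zeta}(e^H)=\sum_{w\in W}\bc(-w\zeta)\,e^{-\ps{w\zeta+\rho}H}\,\Theta_H(w\zeta),\qquad\Theta_H(\zeta)=\sum_{q\in2\N\Pi}\Gamma_q(\zeta)\,e^{-\ps qH}.
\end{equation}
Here $\Gamma_0=1$, $\Gamma_q=0$ for $q\notin2\N\Pi$, and
\begin{equation}\label{rec}
\big(\ps qq+2\ps q\zeta\big)\,\Gamma_q=2\sum_{\alpha\in\Delta^+}m_\alpha\sum_{k\geq1}\ps{q-2k\alpha+\rho+\zeta}\alpha\,\Gamma_{q-2k\alpha}.
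\end{equation}
For each $\varepsilon>0$, Gangolli's estimate $|\Gamma_q(\zeta)|\leq C_\varepsilon e^{\varepsilon\ps\rho q}$ holds uniformly for $\mathrm{Re}\,\zeta\in\fa^+$.

\smallskip
The last estimate also holds for bounded $\zeta$ whose real part is close enough to $\fa^+$. Indeed (\ref{rec}) then gives $|\Gamma_q|\leq C\|q\|^{-1}\sum_{\alpha,k}|\Gamma_{q-2k\alpha}|$, and one concludes by induction. Let $\fa_\varepsilon=\{H:\ps\alpha H\geq\varepsilon\text{ for all }\alpha\in\Pi\}$. On both ranges of $\zeta$, the function $\Theta_H$ is thus bounded uniformly in $H\in\fa_\varepsilon$, and it is holomorphic near $\fa^++i\fa$. We put
$$\cP_H=\prod_{\alpha\in\Delta_0^+}\big(\ps\alpha H-\partial_\alpha\big),\qquad\text{so that}\qquad\varpi(-\partial)\big(e^{-\ps\cdot H}\psi\big)=e^{-\ps\cdot H}\,\cP_H\psi .$$
Multiply (\ref{HC}) by $\varpi(-\zeta)$, use $\varpi(w\zeta)=\det(w)\varpi(\zeta)$, and apply $\varpi(-\partial)$ at $\zeta=0$. With $\bb^-(\zeta)=\bb(-\zeta)$, we obtain
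\begin{equation}\label{Xi}
e^{\ps\rho H}\,\Xi(e^H)=\gamma\ \cP_H(\bb^-\Theta_H)(0).
\end{equation}

For $I\subset\Pi$, let $W_I$ be the group generated by the corresponding reflections, and let $\Delta_I$ be the set of roots of $\Delta_0^+$ lying in the span of $I$. We factor $\varpi=\varpi_I\varpi^I$ and $\bb=\bb_I\bb^I$, where the lower index collects the roots of $\Delta_I$. We say that a sequence $H_j\in\fa_\varepsilon$ has \emph{type} $(I,Y)$ if $\ps\alpha{H_j}\to\infty$ for $\alpha\in\Pi\setminus I$ and the orthogonal projection of $H_j$ on the span of $I$ tends to $Y$. In that case $\varpi^I(H_j)\asymp[H_j]$. Every sequence in $\fa_\varepsilon$ has a subsequence of some type.

\begin{alem}\label{A1}
Let $(H_j)$ have type $(I,Y)$. There is $\beta>0$, depending only on $(I,Y)$, such that:
\begin{enumerate}[(a)]
\item $e^{\ps\rho{H_j}}\,\Xi(e^{H_j})/\varpi^I(H_j)\to\beta$;
\item if $s_j\to s\in\fa^+\cap I^\perp$, and if $A$ is holomorphic and $W_I$-invariant near $s$, then
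$$\frac{\cP_{H_j}(A\,\Theta_{H_j}/\bb)(s_j)}{\varpi^I(H_j)}\longrightarrow\frac{A(s)\,\beta}{\gamma\,\bb(0)\,\bb(s)} .$$
\end{enumerate}
For $I=\emptyset$ one has $\beta=\gamma\,\bb(0)$.
\end{alem}

\begin{proof}
By dominated convergence, $\Theta_{H_j}$ tends locally uniformly to $\Theta_I=\sum_{q\in2\N I}\Gamma_qe^{-\ps qY}$. The coefficients of $\cP_{H_j}/\varpi^I(H_j)$ tend to those of $\cP_I=\prod_{\alpha\in\Delta_I}(\ps\alpha Y-\partial_\alpha)$. For $q\in2\N I$, the recursion (\ref{rec}) involves only roots in the span of $I$. So $\Theta_I$ is invariant under translations by $I^\perp$, and so is $\bb_I^-$. Consequently $\cP_I(\bb_I^-\Theta_I)$ takes a constant value $\beta_0$ on $\fa^+\cap I^\perp$.

Let $F$ and $\psi$ be holomorphic near a point $s\in I^\perp$, with $F$ invariant under $W_I$. We claim that
\begin{equation}\label{anti}
\cP_I(F\psi)(s)=F(s)\,\cP_I\psi(s).
\end{equation}
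Since $\cP_I=e^{\ps\cdot Y}\varpi_I(-\partial)e^{-\ps\cdot Y}$, it is enough to prove this with $\varpi_I(\partial)$ in place of $\cP_I$. The point $s$ is fixed by $W_I$, so neither side changes when $\psi$ is replaced by its antisymmetrization under $W_I$. This antisymmetrization is divisible by $\varpi_I$, and so it vanishes at $s$ to order $|\Delta_I|$. No derivative can then fall on $F$, which proves (\ref{anti}).

The functions $\bb^I$ and $\bb_I\bb_I^-$ are $W_I$-invariant. Apply (\ref{anti}) at $0$, with $F(\zeta)=\bb^I(-\zeta)$, in formula (\ref{Xi}). This gives (a) with $\beta=\gamma\,\bb^I(0)\beta_0$, and $\beta>0$ by (\ref{anker}). For (b), write $A/\bb=F\,\bb_I^-$ with $F=A/(\bb^I\bb_I\bb_I^-)$. By (\ref{anti}), the limit is $F(s)\beta_0$. This is the stated value because $\bb_I(s)=\bb_I(0)$.
\end{proof}

\subsection{Proof of Proposition~\ref{P2}}

Set $F_n=h'*\mu^n*h$ and $\psi=\hat h\hat h'$. Formula (\ref{inv}) holds for each function $h'*\delta_x*h$. By Fubini's theorem it holds for $F_n$, with $\hat F_n=\psi\int\varphi_\zeta\,d\mu^n$. Let $s\in\fa^+\cap\overline B_{R'}$.

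\smallskip\noindent$\bullet$ {\it Away from the walls.} Let $H\in\fa_\varepsilon$. We insert (\ref{HC}) in (\ref{inv}), use the $W$-invariance, and shift the contour to $\zeta=s+i\xi$. This gives
$$e^{\ps\rho H}F_n(e^H)=(2\pi)^{-d}\int_\fa\hat F_n(\zeta)\,\frac{\varpi(\zeta)}{\bb(\zeta)}\,\Theta_H(\zeta)\,e^{-\ps\zeta H}\,d\xi .$$
The right side is $O(\lambda(s)^ne^{-\ps sH})$, which proves (a) on $\fa_\varepsilon$ for bounded $n$.

Take $\delta$ small. Then $\Lambda$, $L$ and $Q$ extend to $W$-invariant holomorphic functions near the set $\{\|s\|\leq R',\ \|\xi\|\leq2\delta\}$. On this set $Q$ does not vanish, and $\mathrm{Re}\,\Lambda(\zeta)\leq\Lambda(s)-c\|\xi\|^2$. Let $\chi(\xi)$ be a smooth cut-off, equal to $1$ for $\|\xi\|\leq\delta$ and to $0$ for $\|\xi\|\geq2\delta$. By Proposition~\ref{P1}(c), we may replace $\hat F_n$ by $\chi\,\psi L\,e^{n\Lambda}$, at the cost of an error $O(\lambda(s)^ne^{-\ps sH-cn})$.

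The function $e^{-n\Lambda}\varpi(\partial)e^{n\Lambda}$ is a polynomial in $n$ of degree $m$, with leading coefficient $\varpi(\nabla\Lambda)=\varpi Q$. All its coefficients are antisymmetric under $W$, hence divisible by $\varpi$. Therefore
$$\varpi(\partial)\,e^{n\Lambda}=n^m\,\varpi\,Q_n\,e^{n\Lambda},\qquad Q_n=Q+O(1/n),$$
with $Q_n$ holomorphic. For large $n$, we substitute $\varpi e^{n\Lambda}=n^{-m}Q_n^{-1}\varpi(\partial)e^{n\Lambda}$ and integrate by parts. The derivatives of $\chi$ are supported where $\|\xi\|\geq\delta$. With $A_n=\psi L/Q_n$, we find
\begin{multline}\label{ibp}
e^{\ps\rho H}F_n(e^H)=\frac{n^{-m}}{(2\pi)^d}\int_\fa\chi(\xi)\,e^{n\Lambda(\zeta)-\ps\zeta H}\,\cP_H\Big(\frac{A_n\Theta_H}\bb\Big)(\zeta)\,d\xi\\+O\big([H]\,\lambda(s)^ne^{-\ps sH-cn}\big).
\end{multline}
By Cauchy's estimates, $\cP_H(A_n\Theta_H/\bb)$ and its gradient are $O([H])$. The integral is thus $O([H]\,n^{-d/2}\lambda(s)^ne^{-\ps sH})$. With (\ref{anker}), this proves (a) on $\fa_\varepsilon$.

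Now let $(n_j,e^{H_j})$ be directed towards $s$, with $H_j\in\fa_\varepsilon$. We may assume that $(H_j)$ has type $(I,Y)$. Then $\nabla\Lambda(s)\in I^\perp$, and so $s\in I^\perp$. We use (\ref{ibp}) at the point $s_j$, which is a critical point of the exponent, and we replace $\xi$ by $\xi/\sqrt{n_j}$. Dominated convergence gives, with $A=\psi L/Q$,
$$e^{\ps\rho{H_j}}F_{n_j}(e^{H_j})=\frac{n_j^{-\nu/2}\,\lambda(s_j)^{n_j}\,e^{-\ps{s_j}{H_j}}}{(2\pi)^{d/2}(\det\Sigma_s)^{1/2}}\,\Big(\cP_{H_j}\Big(\frac{A\,\Theta_{H_j}}\bb\Big)(s_j)+o([H_j])\Big).$$
The two parts of Lemma~\ref{A1} turn this into (b).

\smallskip\noindent$\bullet$ {\it Up to the walls.} Define $Z$ by $\ps\alpha Z=1$ for all $\alpha\in\Pi$. There is an isotropic $h''\geq0$ in $C_c^\infty(G)$ such that $|h'(e^{\varepsilon Z}x)-h'(x)|\leq\varepsilon\,h''(e^Zx)$ for all $x\in G$ and $\varepsilon\in(0,1]$. For every $H\in\fa^+$, we deduce from (a) on $\fa_1$ and from (\ref{env}) that
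$$|F_n(e^{H+\varepsilon Z})-F_n(e^H)|\leq\varepsilon\ h''*\mu^n*h\,(e^{H+Z})\leq C\varepsilon\,E_n^s(e^H).$$
Taking $\varepsilon=1$ gives (a) everywhere. By (\ref{std}) and (\ref J), replacing $H_j$ by $H_j+\varepsilon Z$ multiplies $E_j$ by $1+O(\varepsilon)$. Letting $j\to\infty$ and then $\varepsilon\to0$ gives (b) for every directed sequence. \qed

\subsection{Proof of Proposition~\ref{P3}}

For each $\alpha\in\Pi$ there is an irreducible representation of $G$ on a Euclidean space $V_\alpha$ with the following properties \cite[Ch.~6]{BQ}. The group $K$ acts by isometries and $\exp\fa$ acts by symmetric operators. The highest weight $\omega_\alpha$ is a positive multiple of the fundamental weight of $\alpha$, and its weight space is a line, spanned by a unit vector $v_\alpha$. Every other weight is $\omega_\alpha-\alpha$ minus a nonnegative combination of simple roots. In $V_\alpha$ we have
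$$\log\|g\|=\ps{\omega_\alpha}{\kappa(g)},\qquad\log\|gkv_\alpha\|=\ps{\omega_\alpha}{\sigma(g,kb_0)} .$$

\begin{alem}\label{A2}
Let $g_j=k_je^{H_j}k_j'$ with $H_j\in\fa^+$ and $k_j\to k$. Let $\alpha\in\Pi$ be such that $\ps\alpha{H_j}\to\infty$. Then every weak cluster point of the probabilities $\tau_j=\Xi(g_j)^{-1}\pi_0(g_j)1\,db$ is carried by the set $\{k''b_0:k''\in K,\ k''v_\alpha=\pm kv_\alpha\}$.
\end{alem}

\begin{proof}
We may assume that $g_j=e^{H_j}$ and $k=e$. Replacing $H_j$ by $H_j+Z$ multiplies $\tau_j$ by a density bounded above and below. So we may also assume that $H_j\in\fa_1$ and that $(H_j)$ has type $(I,Y)$, with $\alpha\notin I$.

Let $y=\exp\omega_\alpha$. Since $\omega_\alpha\in I^\perp$, the sequence $H_j-\omega_\alpha$ also has type $(I,Y)$. Lemma~\ref{A1}(a) gives
$$\int\pi_0(y)1\,d\tau_j=\frac{\Xi(e^{H_j-\omega_\alpha})}{\Xi(e^{H_j})}\longrightarrow e^{\ps\rho{\omega_\alpha}} .$$
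Write $\rho=\sum_{\alpha'\in\Pi}t_{\alpha'}\omega_{\alpha'}$, with all $t_{\alpha'}>0$. For $k''\in K$,
$$\pi_0(y)1\,(k''b_0)=\prod_{\alpha'\in\Pi}\|y^{-1}k''v_{\alpha'}\|^{-t_{\alpha'}}\leq\prod_{\alpha'\in\Pi}e^{t_{\alpha'}\ps{\omega_{\alpha'}}{\omega_\alpha}}=e^{\ps\rho{\omega_\alpha}} .$$
Equality must therefore hold almost everywhere for any cluster point. In the factor $\alpha'=\alpha$, equality forces $k''v_\alpha=\pm v_\alpha$, since the top eigenspace of $y$ in $V_\alpha$ is $\R v_\alpha$.
\end{proof}

Let $(n_j,g_j)$ be directed towards $s$. We first show that
\begin{equation}\label{left}
e^{-\ps s{\kappa(x^{-1}g_j)-\kappa(g_j)}}\,\big(\pi_0(x^{-1}g_j)w,w'\big)=\big(\pi_0(g_j)w,\pi_s(x)w'\big)+o(\Xi(g_j)),
\end{equation}
uniformly for $x$ in a compact set and for $w,w'$ bounded in $C(\cB)$. The difference between the two main terms is at most
\begin{equation}\label{diff}
C\,\Xi(g_j)\int\Big|e^{-\ps s{\kappa(x^{-1}g_j)-\kappa(g_j)}}-e^{-\ps s{\sigma(x^{-1},b)}}\Big|\,d\tau_j(b).
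\end{equation}
We may assume that $x=x_j$ converges, that $k_j\to k$, and that $\tau_j\to\tau$ weakly. The vector $s$ is a combination of those $\omega_\alpha$ for which $\ps\alpha s>0$. For such $\alpha$ we have $\ps\alpha{\kappa(g_j)}\to\infty$, so $e^{\kappa(g_j)}/\|e^{\kappa(g_j)}\|$ tends in $V_\alpha$ to the orthogonal projection on $v_\alpha$. Hence
$$\ps{\omega_\alpha}{\kappa(x^{-1}g_j)-\kappa(g_j)}-\log\|x^{-1}kv_\alpha\|\longrightarrow0 .$$
By Lemma~\ref{A2}, $\log\|x^{-1}kv_\alpha\|=\ps{\omega_\alpha}{\sigma(x^{-1},b)}$ for all $b\in\supp\tau$. The integral in (\ref{diff}) thus tends to $0$, which proves (\ref{left}).

The same argument applies to the sequence $g_j^{-1}$, with $\iota s$ in place of $s$. After transposition it gives
\begin{equation}\label{right}
e^{-\ps s{\kappa(g_jy^{-1})-\kappa(g_j)}}\,\big(\pi_0(g_jy^{-1})w,w'\big)=\big(\pi_0(g_j)\pi_{\iota s}(y^{-1})w,w'\big)+o(\Xi(g_j)).
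\end{equation}
Finally, (\ref{std}) and (\ref J) give, locally uniformly in $x$ and $y$,
$$\mathcal J\big(n_j-k,\kappa(x^{-1}g_jy^{-1})\big)-\mathcal J\big(n_j,\kappa(g_j)\big)=k\Lambda(s)+\ps s{\kappa(x^{-1}g_jy^{-1})-\kappa(g_j)}+o(1).$$
The quantities $\sC(s)$, $u_s$ and $\check u_{\iota s}$ are continuous in $s$. Proposition~\ref{P3} now follows from (\ref{left}), applied to the directed sequence $(n_j,g_jy^{-1})$, and from (\ref{right}). \qed

\end{document}
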